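# Non-VC Set Systems in Planar (Di)Graphs and Lower Bounds for the Wiener Index

Claude

*Autonomous unpublished manuscript*

## Abstract

Set systems of bounded VC dimension have led to truly subquadratic algorithms for distance problems in minor-free graphs. Le and Wulff-Nilsen [LW24] used them to compute the Wiener index, the sum of all distances, and asked which set systems derived from a minor-free graph have bounded VC dimension. We answer this question for systems that compare two distances. We then turn the obstruction into what are, to our knowledge, the first polynomial conditional lower bounds for the Wiener index of planar graphs. More precisely:

1. A system comparing $d(v,s)$ with $d(v,t)$, for prescribed pairs $(s,t)$, has bounded VC dimension in all $K_h$-minor-free graphs ($h\ge5$) if and only if the pairs contain no large matching. In particular, the original Li–Parter system has unbounded VC dimension in unweighted planar graphs, which settles an open problem of [LW24].
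2. Under the hyperclique hypothesis, the Wiener index requires $n^{4/3-o(1)}$ time in weighted undirected planar graphs, and $n^{7/6-o(1)}$ time in *unweighted* planar digraphs.
3. In weighted planar graphs, the Wiener index is at least as hard as Exact Triangle on $\Theta(\sqrt n)$ vertices. Computing the distance sum of every vertex in almost linear time would solve all-pairs shortest paths in *general* graphs, with polynomially bounded integer weights, in almost quadratic time.
4. In unweighted undirected planar graphs, combinatorial algorithms require $n^{4/3-o(1)}$ time under the Boolean matrix multiplication conjecture.

## 1 Introduction

For decades, computing the diameter or the Wiener index of a planar graph took essentially as long as listing all distances. Cabello [Cab19] broke this barrier with Voronoi diagrams, and Gawrychowski et al. [GKMSW21] reduced the time for both problems to $\tilde O(n^{5/3})$. A second approach, based on VC dimension, brought truly subquadratic algorithms to unweighted minor-free graphs [DHV22, LW24] and digraphs [LW24, KZ25]. Progress continues: faster planar diameter algorithms appeared in 2026 [FMW26, ZP26], and exact planar distance oracles can now be built in almost linear time [MP26]. One might expect almost linear time for the Wiener index as well.

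Known lower bounds do not rule this out. Those for sparse graphs and graphs of logarithmic treewidth [RV13, AVW16] use instances with large clique minors. Those for planar graphs concern dynamic problems [AD16, AMW23], representation size [GPPR04, AGMW18], or other tasks, such as sparsest cut and distributed computation [ACK20]. We know of no earlier polynomial lower bound for the Wiener index in any proper minor-closed class.

> **Research Goal.** Locate the boundary of the VC method in minor-free graphs, and decide whether it marks a computational barrier.

### 1.1 VC Set Systems and Dimension

A family $\mathcal F$ *shatters* a set $Y$ if every subset of $Y$ equals $Y\cap X$ for some $X\in\mathcal F$. The *VC dimension* of $\mathcal F$ is the largest size of a shattered set.

**Definition 1.** Let $G$ be a connected undirected graph, let $M\subseteq\mathbb R$, and let $\Pi$ be an orientation of a simple graph with $V(\Pi)\subseteq V(G)$. The *comparison system* $\mathcal C_{G,M}(\Pi)$ has ground set $E(\Pi)\times M$ and consists of the sets
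$$X_v=\{((s,t),\Delta): d_G(v,s)-d_G(v,t)\le\Delta\},\qquad v\in V(G).$$

Li and Parter [LP19] studied the case where $\Pi$ is a path with arcs $(s_i,s_{i-1})$. They bounded the VC dimension by 3 when $G$ is planar and the terminals $s_i$ appear in order around a face. Le and Wulff-Nilsen replaced the path by a star and removed the restriction on the terminals.

**Theorem 1** (Le and Wulff-Nilsen [LW24]). *If $G$ is edge-weighted and $K_h$-minor-free, and every arc of $\Pi$ has the form $(s_i,s_0)$, then $\mathcal C_{G,M}(\Pi)$ has VC dimension at most $h-1$.*

They asked whether the path system also has bounded VC dimension for arbitrary terminals. More broadly, they asked for a necessary and sufficient condition for bounded VC dimension.

### 1.2 Our Results and Techniques

For comparison systems, the condition is the matching number of $\Pi$.

**Theorem 2.** *Let $\nu$ be the size of a maximum matching in $\Pi$.*

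*(a) For every edge-weighted $K_h$-minor-free $G$ and every $M$, the VC dimension of $\mathcal C_{G,M}(\Pi)$ is at most $2\nu(h-1)$.*

*(b) There is an unweighted planar graph $G$ with $O(8^\nu+|V(\Pi)|)$ vertices for which $\mathcal C_{G,\{0\}}(\Pi)$ has VC dimension at least $\nu$.*

Thus the Li–Parter system can have VC dimension $\Omega(\log n)$, the largest order possible for $n$ sets.

Our main result shows that this failure has algorithmic consequences. It uses the following standard assumption.

**Hyperclique hypothesis** [LVW18]. For no $\delta>0$ does a randomized $O(N^{4-\delta})$-time algorithm decide whether an $N$-vertex 3-uniform hypergraph has four vertices all of whose triples are hyperedges.

A refutation would also solve Max-3-SAT in $O((2-\delta')^N)$ time for some $\delta'>0$ [LVW18]. The hypothesis applies to all algorithms, including those that use fast matrix multiplication.

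**Theorem 3.** *Assume the hyperclique hypothesis, and let $\varepsilon>0$. The Wiener index cannot be computed*

*(a) in $O(n^{4/3-\varepsilon})$ time in undirected planar graphs with positive integer weights of size $O(n^{3/2})$, or*

*(b) in $O(n^{7/6-\varepsilon})$ time in unweighted acyclic planar digraphs.*

Triangle problems give larger exponents. The *distance sum* of a vertex $v$ is $\sum_u d(v,u)$.

**Theorem 4.** *Let $k,K\ge2$. The following reductions produce undirected planar graphs with $O(k^2)$ vertices and positive integer weights $O(k^2K)$, in $O(k^2)$ time per graph.*

*(a) Exact Triangle, that is, counting zero-weight triangles in a complete tripartite graph with parts of size $k$ and integer weights in $[-K,K]$, reduces to 12 Wiener index computations.*

*(b) The $(\min,+)$-product of two $k\times k$ integer matrices with entries in $[-K,K]$ reduces to $O(\log K)$ computations of all distance sums.*

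Hence, for polynomially bounded weights, the exponent of the planar Wiener index is at least half that of Exact Triangle. We do not assume that the latter is 3, since truly subcubic all-pairs shortest paths has recently been announced [Sub26].

**Theorem 5.** *Counting triangles in a tripartite graph with parts of sizes $k,k,k^2$ reduces, in $O(k^3)$ time, to 12 Wiener index computations in unweighted undirected planar graphs with $O(k^3)$ vertices and maximum degree 4. An $O(n^{4/3-\varepsilon})$-time algorithm for these graphs, with $\varepsilon\le 1/3$, therefore counts triangles in $N$-vertex graphs in $O(N^{3-3\varepsilon/2})$ time.*

The reductions use no matrix multiplication. The combinatorial Boolean matrix multiplication conjecture excludes truly subcubic combinatorial triangle detection [VW18]. Under it, Theorems 4 and 5 give combinatorial lower bounds of $n^{3/2-o(1)}$ with weights and $n^{4/3-o(1)}$ without.

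**Techniques.** A weighted grid can store an arbitrary matrix in its boundary distances, but only on top of a much larger background term. Such grids are due to Gavoille et al. [GPPR04] and were developed in [AD16, AGMW18]. We give each source–target pair *two* routes, through two grids with the same background. The choice between the routes then depends on the stored entries, and finite differences of the Wiener index count the pairs whose routes tie. The closest precursor is the two-sided digraph that [LW24] uses to show that shortest path trees have unbounded VC dimension.

Hypercliques require four tables, one for each triple. We store two in the grids and two in two-dimensional arrays of sources and targets. Behrend sets remove spurious solutions, a use that goes back to Ruzsa and Szemerédi [RS78].

**Limitations.** We prove no lower bound for the diameter, and our exponents do not reach the $5/3$ of [GKMSW21]. Theorem 2 characterizes comparison systems only.

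## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$ and work in the word RAM. The Wiener index $W(G)$ of a connected undirected graph sums the distances over unordered pairs. For a digraph, it sums all finite distances over ordered pairs.

For disjoint $S,T\subseteq V(G)$, let
$$F_G(S,T)=\sum\,(d_G(s,t)+2),$$
where the sum is over $s\in S$ and $t\in T$ at finite distance.

**Lemma 1.** *For planar $G$, the value $F_G(S,T)$ is determined by the Wiener indices of four planar graphs, each obtained from $G$ by adding at most $|S|+|T|$ leaves.*

*Proof.* Let $G_{S,T}$ be $G$ with a leaf attached by a unit edge to each vertex of $S\cup T$. In a digraph, direct these edges into $S$ and out of $T$. Consider
$$W(G_{S,T})-W(G_{S,\emptyset})-W(G_{\emptyset,T})+W(G).$$
Every pair cancels, except those consisting of an $S$-leaf and a $T$-leaf. These contribute $F_G(S,T)$. ∎

**Lemma 2** (Behrend [Beh46]). *There is a set $Y\subseteq[m]$ of size $m^{1-o(1)}$ with no nontrivial three-term arithmetic progression. It can be constructed in $O(m^2)$ time.*

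## 3 VC Dimension of Comparison Systems

### 3.1 Storing a matrix in a grid

Let $R\ge1$ and $C\in\{0,\dots,R\}^{k\times k}$. Put $C(i,0)=0$ and
$$H=2R(k+1),\qquad \Phi(i,j)=(i+j)H-2Rij.$$

The graph $\Gamma(C)$ has vertices $(i,j)$ for $i,j\in[k]$, and terminals $x_i=(i,0)$ and $y_j=(0,j)$. For all $i,j\in[k]$ it has:

- a *vertical* edge between $(i-1,j)$ and $(i,j)$, of weight $H$;
- a *horizontal* edge between $(i,j-1)$ and $(i,j)$, of weight
$$w(i,j)=H-2Ri+C(i,j)-C(i,j-1).$$

All weights are integers in $[1,H]$. The graph is planar, and its terminals appear on the outer face in the order $x_k,\dots,x_1,y_1,\dots,y_k$.

**Lemma 3.** *We have $d_{\Gamma(C)}(x_i,y_j)=\Phi(i,j)+C(i,j)\le2kH$. The distance is attained by following row $i$ to column $j$, and then column $j$ to $y_j$.*

*Proof.* The stated path has this length, because the entries of $C$ telescope. It has at most $2k$ edges.

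Consider any path from $x_i$ to $y_j$, and let $\rho\ge i$ be the largest row index it visits. It has at least $2\rho-i$ vertical edges. For each $c\in[j]$, it crosses from column $c-1$ to column $c$ in a row of index at most $\rho$. The weight $w(\cdot,c)$ is nonincreasing, since $C(\cdot,c)-C(\cdot,c-1)$ takes values in $[-R,R]$. So the path has length at least
$$(2\rho-i)H+\sum_{c\le j}w(\rho,c)=\Phi(i,j)+(\rho-i)(2H-2Rj)+C(\rho,j).$$
For $\rho=i$ this is the claimed value. For $\rho>i$ it is at least $\Phi(i,j)+R$, because $2H-2Rj\ge R$. ∎

### 3.2 The double grid

Let $L\ge4kH$ be an integer. Take $\Gamma(C)$, with terminals $x_i,y_j$, and $\Gamma(0)$, with terminals $x_i',y_j'$. Use the same $R$ for both. Join $x_i$ to $x'_i$ by a path $P_i$, and join $y_j$ to $y'_j$ by a path $Q_j$. Each of these *connecting paths* has length $2L$.

Call the result $D(C)$. It is planar: draw the grids as mirror images on two hemispheres, with the connecting paths crossing the equator.

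For integers $a,b$ with $|a|,|b|\le L/4$, define two points:

- $s(i,a)$ is the point of $P_i$ at distance $L+a$ from $x_i$ along $P_i$;
- $t(j,b)$ is the point of $Q_j$ at distance $L-b$ from $y_j$ along $Q_j$.

We subdivide the paths to make such points vertices when needed.

**Lemma 4.** *In $D(C)$,*
$$d(s(i,a),t(j,b))=2L+\Phi(i,j)+\min\{a-b+C(i,j),\ b-a\},\tag{1}$$
$$d(s(i,0),y_j)-d(s(i,0),y'_j)=C(i,j).\tag{2}$$

*Proof.* A simple path from $s(i,a)$ to $t(j,b)$ begins with a part of $P_i$ and ends with a part of $Q_j$, each of length at least $3L/4$. If it contains a whole connecting path in between, its length is at least $7L/2$. Otherwise its middle part stays in one grid, and Lemma 3 gives the two alternatives in (1). The smaller alternative is at most $2L+2kH<7L/2$. This proves (1).

Similarly, a path from $s(i,0)$ that contains a whole connecting path has length at least $3L$. Hence the two distances in (2) are $L+\Phi(i,j)+C(i,j)$ and $L+\Phi(i,j)$. ∎

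### 3.3 Proof of Theorem 2

**Part (a).** The endpoints of a maximum matching form a vertex cover of $\Pi$ of size $2\nu$. Assign each arc to one of its endpoints in the cover. This splits a shattered set into at most $2\nu$ shattered parts. Consider the part assigned to a vertex $s_0$.

An element $((s,s_0),\Delta)$ already has the form required by Theorem 1. An element $((s_0,s),\Delta)$ belongs to $X_v$ exactly when $d(v,s)-d(v,s_0)\ge-\Delta$. Since $G$ is finite, this is the negation of $d(v,s)-d(v,s_0)\le\Delta'$ for some $\Delta'$ slightly below $-\Delta$. Negating some of the tests preserves shattering. By Theorem 1, the part has at most $h-1$ elements.

**Part (b).** Let $k=2^\nu$, $R=1$ and $L=4kH$. For $j\le\nu$, let $C(i,j)$ be the $j$-th bit of $i-1$. Set all other entries to zero. Subdividing $D(C)$ into unit edges gives a planar graph with $O(k^2H+kL)=O(8^\nu)$ vertices.

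Identify the $j$-th arc of a maximum matching with $(y_j,y'_j)$, and add the remaining vertices of $\Pi$ as leaves. By (2), the element $((y_j,y_j'),0)$ belongs to $X_{s(i,0)}$ exactly when $C(i,j)=0$. These $\nu$ elements are therefore shattered. ∎

**Remark 1.** Equation (2) survives the deletion of the paths $Q_j$, after which all $y_j,y_j'$ lie on one face. So the theorem of Li and Parter needs the *order* of the terminals around the face, as well as their location.

## 4 Lower Bounds from Triangles

### 4.1 Counting ties

Let $E\in\{0,\dots,\mu\}^{k\times k}$ with $\mu\ge1$. Let $A_i,B_j\subseteq\{0,\dots,U\}$ for $i,j\in[k]$. For a quadruple $(i,a,j,b)$ with $a\in A_i$ and $b\in B_j$, write
$$z=a+E(i,j)-b.$$

**Lemma 5.** *The number of quadruples with $z=0$ is determined by 12 Wiener indices of undirected planar graphs of maximum degree 4. We may take these graphs to be either*

*(i) weighted, with $O(k^2+\sum|A_i|+\sum|B_j|)$ vertices and weights $O(k^2\mu+U)$, or*

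*(ii) unweighted, with $O(k^3\mu+kU)$ vertices.*

*Proof.* Use $D(2E)$ with $R=2\mu$ and $L=4kH+4(U+1)$. For $\sigma\in\{-1,0,1\}$, equation (1) becomes
$$d(s(i,a+\sigma),t(j,b))=2L+\Phi(i,j)+E(i,j)-|z+\sigma|.\tag{3}$$
Let
$$S_\sigma=\{s(i,a+\sigma):i\in[k],\,a\in A_i\},\qquad T=\{t(j,b):j\in[k],\,b\in B_j\},$$
and put $F_\sigma=F_{D(2E)}(S_\sigma,T)$.

For an integer $z$, the quantity $|z+1|+|z-1|-2|z|$ is 2 if $z=0$ and is 0 otherwise. So the required count is $(2F_0-F_1-F_{-1})/2$. Lemma 1 computes each $F_\sigma$ with four Wiener indices. Its leaves are attached to vertices of degree 2.

For (i), subdivide the connecting paths only at the points used. For (ii), subdivide every edge into unit edges; the total weight is $O(k^2H+kL)=O(k^3\mu+kU)$. ∎

### 4.2 Unweighted graphs: proof of Theorem 5

Index the two small parts by $[k]$ and the large part by $[k^2]$. Let $A_i$ consist of the numbers $2\ell$ for which $\ell$ is a neighbor of $i$ in the large part, and define $B_j$ in the same way. Set $E(i,j)=0$ if $i$ and $j$ are adjacent, and $E(i,j)=1$ otherwise.

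By parity, the quadruples with $z=0$ correspond exactly to the triangles. Lemma 5(ii), with $\mu=1$ and $U=2k^2$, gives the reduction.

For an $N$-vertex graph, take $k=\lceil\sqrt N\rceil$ and split the vertices into at most $k$ groups of size at most $k$. Form one instance for each ordered pair of groups, with the whole vertex set as the large part. Each triangle is counted six times in total. The running time is $O(N\cdot(N^{3/2})^{4/3-\varepsilon})=O(N^{3-3\varepsilon/2})$. ∎

### 4.3 Weighted graphs: proof of Theorem 4

**Part (a).** Let the weights be $w_1(i,j)$, $w_2(j,\ell)$ and $w_3(\ell,i)$, and put $K'=3K+1$. Define
$$E(i,j)=w_1(i,j)+K,$$
$$A_i=\{K'\ell+w_3(\ell,i):\ell\in[k]\},\qquad B_j=\{K'\ell'+K-w_2(j,\ell'):\ell'\in[k]\}.$$
Then
$$z=K'(\ell-\ell')+w_1(i,j)+w_2(j,\ell')+w_3(\ell,i).\tag{4}$$
The three weights sum to less than $K'$ in absolute value. Hence $z=0$ exactly when $\ell=\ell'$ and the triangle $(i,j,\ell)$ has weight zero. Apply Lemma 5(i) with $\mu=2K$ and $U=O(kK)$.

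**Part (b).** Use the same graph, and compute all distance sums with and without leaves attached to $T$. Subtracting gives $\sum_{t\in T}d(s,t)$ for every vertex $s$.

Fix $(\ell,i)$ and let $a$ be the corresponding element of $A_i$. By (3), the value at $s(i,a)$ minus the value at $s(i,a+1)$ is
$$\sum_{j,b}(|z+1|-|z|)=k^2-2\,\#\{(j,b):z<0\}.$$
By (4), exactly $k(k-\ell)$ of the pairs with $z<0$ have $\ell'>\ell$. The others correspond to the negative triangles through the edge $(\ell,i)$. So we learn, for all $(\ell,i)$ at once, whether
$$\min_j\,(w_1(i,j)+w_2(j,\ell))<-w_3(\ell,i).$$
Let $w_1,w_2$ be the input matrices, and replace $K$ by $2K+1$ to cover all thresholds. Simultaneous binary search on the entries of $w_3$ finds the product in $O(\log K)$ rounds. ∎

## 5 Lower Bounds from Hypercliques

### 5.1 The four-table problem

Let $k=pq$, and divide $[k]$ into $q$ *blocks* of $p$ consecutive indices. Write $(r;u)$ for the $u$-th index of block $r$. An instance consists of:

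- two sets $S,T\subseteq[k]^2$;
- matrices $C_1^r,C_2^r\in\{0,1\}^{p\times p}$ for each $r\in[q]$, all vanishing in row $p$ and in column 1.

A *solution* is a pair
$$s=((r_1;u),(r_2;v))\in S,\qquad t=((r_1;u'),(r_2;v'))\in T$$
such that
$$u'-u=v'-v\qquad\text{and}\qquad C_1^{r_1}(u,u')=C_2^{r_2}(v,v')=1.$$

**Lemma 6.** *For all $m,q\ge1$, detecting a 4-hyperclique with one vertex in each of four given sets, of sizes $m^{2-o(1)}$, $m^2$, $qm^2$ and $qm^2$, reduces to a four-table instance with $q$ blocks and $p=O(m^3)$. Given constant-time access to the hyperedges, the reduction takes $O(q^2m^6)$ time.*

*Proof.* Take $Y$ from Lemma 2 and let $Z=\{(x+y,x):x\in[m],\,y\in Y\}$. Then $|Z|=m^{2-o(1)}$. Suppose $Z$ contains $(x,y)$, $(x+\lambda,y)$ and $(x,y+\lambda)$. Then $Y$ contains $x-y$ and $x-y\pm\lambda$, so $\lambda=0$.

Give distinct labels to the vertices within each of the four sets, as follows.

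| Vertex | Label | Range |
|---|---|---|
| $\alpha$ | $\mathbf a=(0,x,y)$ | $(x,y)\in Z$ |
| $\beta$ | $\mathbf b=(x,0,y)$ | $x,y\in[m]$ |
| $\gamma$ | a block $r_1$ and $\mathbf c=(x,y,0)$ | $x,y\in[m]$ |
| $\delta$ | a block $r_2$ and $\mathbf d=(x,y,-x-y)$ | $x,y\in[m]$ |

Put $\tau=9m$ and $p=2\tau^3$. Encode a vector by
$$\langle\mathbf z\rangle=\tau^3+z_1+z_2\tau+z_3\tau^2.$$
Label entries have absolute value at most $2m$, so a sum of two labels is encoded in $[2,p-1]$. Moreover, $z_1+z_2\tau+z_3\tau^2=0$ forces $\mathbf z=0$ whenever all $|z_i|\le8m$. Thus the equalities between encodings used below also hold between the vectors.

Associate with the labels the indices
$$u=\langle\mathbf a+\mathbf c\rangle,\quad v=\langle\mathbf a+\mathbf d\rangle,\quad u'=\langle\mathbf b+\mathbf c\rangle,\quad v'=\langle\mathbf b+\mathbf d\rangle.$$
Starting from empty sets and zero matrices, process the hyperedges:

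- for $\{\alpha,\beta,\gamma\}$, set $C_1^{r_1}(u,u')=1$;
- for $\{\alpha,\beta,\delta\}$, set $C_2^{r_2}(v,v')=1$;
- for $\{\alpha,\gamma,\delta\}$, put $((r_1;u),(r_2;v))$ in $S$;
- for $\{\beta,\gamma,\delta\}$, put $((r_1;u'),(r_2;v'))$ in $T$.

A hyperclique gives a solution. Conversely, take a solution. Choose hyperedges responsible for its entries in $C_1,C_2,S,T$, and let their vectors be, respectively,
$$(\mathbf a,\mathbf b,\mathbf c),\quad(\mathbf a',\mathbf b',\mathbf d'),\quad(\mathbf a'',\mathbf c'',\mathbf d''),\quad(\mathbf b^*,\mathbf c^*,\mathbf d^*).$$
Their block labels agree by the definition of a solution. For the vectors, we have three relations.

- From $u'-u=v'-v$ we get $\mathbf a'-\mathbf a=\mathbf b'-\mathbf b$. This vector has the form $(0,0,\lambda)$.
- The two expressions for $u$ give $\mathbf a''-\mathbf a=\mathbf c-\mathbf c''$. This vector has the form $(0,\lambda',0)$.
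- The two expressions for $v$ give $\mathbf a''-\mathbf a'=\mathbf d'-\mathbf d''$. Its coordinates sum to zero, so $\lambda'=\lambda$.

The property of $Z$, applied to $\mathbf a,\mathbf a'',\mathbf a'$, gives $\lambda=0$. Hence $\mathbf a=\mathbf a'=\mathbf a''$, $\mathbf b=\mathbf b'$, $\mathbf c=\mathbf c''$ and $\mathbf d'=\mathbf d''$.

Finally, the expressions for $u'$ and $v'$ give
$$\mathbf b^*-\mathbf b=\mathbf c-\mathbf c^*=\mathbf d'-\mathbf d^*.$$
The second coordinate, the third coordinate and the coordinate sum of this vector all vanish, so it is zero. The four hyperedges therefore form a hyperclique. ∎

### 5.2 The planar layout

Take two $k\times k$ grids $\Sigma$ and $\Theta$, each with vertex set $[k]^2$. We regard $S$ as a subset of $\Sigma$ and $T$ as a subset of $\Theta$. For $\iota\in[k]$, define:

- on *side 1*, exit $\iota$ is $(\iota,1)\in\Sigma$ and entry $\iota$ is $(\iota,k)\in\Theta$;
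- on *side 2*, exit $\iota$ is $(1,\iota)\in\Sigma$ and entry $\iota$ is $(k,\iota)\in\Theta$.

For each side $e\in\{1,2\}$ and each block $r$, add a copy of the $p\times p$ grid $\Gamma(C_e^r)$ with $R=1$. For every $u\in[p]$, add two *links*:

- one from exit $(r;u)$ of side $e$ to $x_u$, of weight $\Lambda+u^2-(4p+2)u$;
- one from $y_u$ to entry $(r;u)$ of side $e$, of weight $\Lambda+u^2-2u$.

The integer $\Lambda$ is chosen below. All link weights lie in $[\Lambda-6p^2,\Lambda+p^2]$.

**Planarity.** Around each of $\Sigma$ and $\Theta$, the attachment points appear in the cyclic order $k,\dots,1$ of side 1, followed by $1,\dots,k$ of side 2. Draw $\Sigma$ and $\Theta$ on the two caps of a cylinder, with each exit above the corresponding entry. Every block on each side then has its own vertical strip. Its copy of $\Gamma$ fits in this strip, because of the order of its terminals.

**Crossing a block.** Put $\psi(z)=z^2+2pz$. By Lemma 3, with $H=2p+2$, the shortest way from exit $(r;u)$ to entry $(r;u')$ through two links and $\Gamma(C_e^r)$ has length
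$$2\Lambda+\psi(u'-u)+C_e^r(u,u').\tag{5}$$

**Counting solutions.** We build four graphs, in which $C_1$, $C_2$, both, or neither is replaced by zero matrices. For $s\in\Sigma$ and $t\in\Theta$ at finite distance, define
$$\partial(s,t)=d_{C_1,C_2}(s,t)-d_{C_1,0}(s,t)-d_{0,C_2}(s,t)+d_{0,0}(s,t).$$
The same pairs are at finite distance in all four graphs. Lemma 1 therefore computes $\sum_{s\in S,\,t\in T}\partial(s,t)$ from 16 Wiener indices.

We use two observations:

- If $d(s,t)$ does not depend on one of $C_1,C_2$, then $\partial(s,t)=0$.
- If $d(s,t)$ is a constant plus $\min\{c_1,c_2\}$, where $c_e$ is an entry of $C_e$, then $\partial(s,t)=c_1c_2$.

### 5.3 Weighted undirected graphs

**Lemma 7.** *For $q=1$, the number of solutions is determined by 16 Wiener indices of undirected planar graphs with $\Theta(p^2)$ vertices and positive integer weights $O(p^3)$.*

*Proof.* Give every edge of $\Sigma$ and $\Theta$ weight $g=6p^2$, and set $\Lambda=(p+2)g$. For $|z|<p$ and $c\in\{0,1\}$, we have $|\psi(z)+c|<g/2$.

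Let $s=(u,v)\in\Sigma$ and $t=(u',v')\in\Theta$. Every $s$–$t$ path uses an even number of links. By (5), the best path with two links that uses exit $\iota$ and entry $\iota'$ of side 1 has length
$$(|u-\iota|+v-1)g+(|u'-\iota'|+p-v')g+2\Lambda+\psi(\iota'-\iota)+C_1(\iota,\iota').$$
This is minimized at $\iota=u$ and $\iota'=u'$, where it is less than $2\Lambda+2pg=4(\Lambda-g)$. A path with four or more links has length at least $4(\Lambda-g)$, so it is not shortest.

Side 2 is symmetric. Hence $d(s,t)$ equals $2\Lambda+(p-1)g$ plus
$$\min\bigl\{(v-v')g+\psi(u'-u)+C_1(u,u'),\ \ (u-u')g+\psi(v'-v)+C_2(v,v')\bigr\}.$$

If $u'-u\ne v'-v$, the multiples of $g$ decide the minimum. The same side then wins in all four graphs, and $\partial(s,t)=0$. If $u'-u=v'-v$, then $\partial(s,t)=C_1(u,u')\,C_2(v,v')$. Summing over $S\times T$ counts the solutions. ∎

### 5.4 Unweighted digraphs

Subdividing the heavy edges of $\Sigma$ and $\Theta$ would be too costly. In a digraph, edge directions can do their job.

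**Lemma 8.** *For every $q$, the number of solutions is determined by 16 Wiener indices of unweighted acyclic planar digraphs with $O(q^2p^2+qp^3)$ vertices.*

*Proof.* Give the edges of $\Sigma$ and $\Theta$ weight 1, and set $\Lambda=6p^2+1$. Orient the graph as follows:

- in $\Sigma$ and $\Theta$, each arc decreases one coordinate;
- links go out of $\Sigma$ and into $\Theta$;
- in each copy of $\Gamma$, horizontal arcs increase the column index and vertical arcs decrease the row index.

The digraph is acyclic. The path in Lemma 3 respects the orientation, so (5) still holds. Now subdivide all arcs into unit arcs. Each of the $2q$ copies of $\Gamma$, together with its links, contributes $O(p^3)$ vertices. This gives the size bound.

Let $s=(i,j)\in\Sigma$ and $t=(i',j')\in\Theta$. An $s$–$t$ path crosses exactly one copy of $\Gamma$. On side 1, it may use any exit $\iota\le i$ and any entry $\iota'\ge i'$ that lie in a common block. Put
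$$\ell_0=i+j-i'-j'+k-1+2\Lambda,\qquad \xi(z)=z+\psi(z).$$
By (5), the best such path has length $\ell_0+\xi(\iota'-\iota)$ plus the corresponding entry of $C_1$.

On side 2 the same formula holds, with $\iota\le j$, $\iota'\ge j'$, and $C_2$ in place of $C_1$. The term $\ell_0$ is the same. So
$$d(s,t)=\ell_0+\min\{f_1,f_2\},$$
where $f_e$ is the optimum of the remaining terms on side $e$, possibly infinite.

For $z\ge-(p-1)$, we have $\xi(z+1)-\xi(z)\ge4$, whereas matrix entries differ by at most 1. Within a given block it is therefore best to take the largest available exit and the smallest available entry. There are two cases for side 1.

- **$i=(r_1;u)$ and $i'=(r_1;u')$ lie in the same block.** Only this block is usable, and $f_1=\xi(u'-u)+C_1^{r_1}(u,u')$.
- **$i$ and $i'$ lie in different blocks.** Every usable block precedes the block of $i$ or follows the block of $i'$. Its best path therefore uses its last exit or its first entry. The matrix vanishes there, so $f_1$ does not depend on $C_1$.

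The same cases apply to $f_2$. Thus $\partial(s,t)=0$ unless $i,i'$ share a block and $j,j'$ share a block. In that situation, write $j=(r_2;v)$ and $j'=(r_2;v')$.

If $u'-u\ne v'-v$, the two values of $\xi$ differ by at least 4. The same side then wins in all four graphs, and $\partial(s,t)=0$. Otherwise, $\partial(s,t)=C_1^{r_1}(u,u')\,C_2^{r_2}(v,v')$. Summing over $S\times T$ counts the solutions. ∎

### 5.5 Proof of Theorem 3

Store the $N$-vertex hypergraph in an array of size $N^3$. Choose $m,q$ with $qm^2\le N$. Split four copies of the vertex set into groups of the sizes in Lemma 6, padding with isolated vertices. Testing every choice of four groups gives
$$\frac{N^4}{q^2m^{8-o(1)}}$$
four-table instances, each with $p=O(m^3)$. Every graph below is built in time linear in its size bound. We may assume $\varepsilon\le1/6$, so the Wiener index computations dominate the running time.

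**Part (a).** Take $q=1$ and $m=\lfloor\sqrt N\rfloor$. There are $N^{o(1)}$ instances. Lemma 7 produces graphs with $n=O(N^3)$ vertices and weights $O(n^{3/2})$. An $O(n^{4/3-\varepsilon})$-time algorithm would detect a hyperclique in $N^{4-3\varepsilon+o(1)}$ time.

**Part (b).** Take $m=\lfloor N^{1/5}\rfloor$ and $q=m^3$. There are $N^4/m^{14-o(1)}$ instances. Lemma 8 produces digraphs with $n=O(m^{12})$ vertices. An $O(n^{7/6-\varepsilon})$-time algorithm would detect a hyperclique in time
$$N^4\,m^{-14+o(1)}\,m^{14-12\varepsilon}=N^{4-12\varepsilon/5+o(1)}.$$

Both bounds contradict the hyperclique hypothesis. If the assumed algorithm is randomized, repeat each call $O(\log N)$ times and take the majority. ∎

## 6 Conclusion

Comparing distances across many disjoint pairs destroys bounded VC dimension, even in planar graphs. The same phenomenon rules out almost linear time for the Wiener index under the hyperclique hypothesis.

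Three questions remain. First, can the Wiener index of an unweighted undirected planar graph be computed in $n^{4/3+o(1)}$ time, matching Theorem 5 for combinatorial algorithms? Second, does the hyperclique hypothesis give a superlinear bound for these graphs? Our proofs of Theorem 3 need either weights or directions. Third, can the exponents $4/3$ and $7/6$ in that theorem be raised?

## References

- **[ACK20]** A. Abboud, V. Cohen-Addad, P. N. Klein. New hardness results for planar graph problems in P and an algorithm for sparsest cut. STOC 2020.
- **[AD16]** A. Abboud, S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. FOCS 2016.
- **[AGMW18]** A. Abboud, P. Gawrychowski, S. Mozes, O. Weimann. Near-optimal compression for the planar graph metric. SODA 2018.
- **[AMW23]** A. Abboud, S. Mozes, O. Weimann. What else can Voronoi diagrams do for diameter in planar graphs? ESA 2023.
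- **[AVW16]** A. Abboud, V. Vassilevska Williams, J. Wang. Approximation and fixed parameter subquadratic algorithms for radius and diameter in sparse graphs. SODA 2016.
- **[Beh46]** F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Natl. Acad. Sci. USA*, 1946.
- **[Cab19]** S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. *ACM Trans. Algorithms*, 2019.
- **[DHV22]** G. Ducoffe, M. Habib, L. Viennot. Diameter, eccentricities and distance oracle computations on $H$-minor free graphs and graphs of bounded (distance) Vapnik–Chervonenkis dimension. *SIAM J. Comput.*, 2022.
- **[FMW26]** V. Fredslund-Hansen, S. Mozes, O. Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187.
- **[GKMSW21]** P. Gawrychowski, H. Kaplan, S. Mozes, M. Sharir, O. Weimann. Voronoi diagrams on planar graphs, and computing the diameter in deterministic $\tilde O(n^{5/3})$ time. *SIAM J. Comput.*, 2021.
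- **[GPPR04]** C. Gavoille, D. Peleg, S. Pérennes, R. Raz. Distance labeling in graphs. *J. Algorithms*, 2004.
- **[KZ25]** A. Karczmarz, D. W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. SODA 2025.
- **[LP19]** J. Li, M. Parter. Planar diameter via metric compression. STOC 2019.
- **[LVW18]** A. Lincoln, V. Vassilevska Williams, R. Williams. Tight hardness for shortest cycles and paths in sparse graphs. SODA 2018.
- **[LW24]** H. Le, C. Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. SODA 2024; arXiv:2304.01790.
- **[MP26]** S. Mozes, D. Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313.
- **[RS78]** I. Z. Ruzsa, E. Szemerédi. Triple systems with no six points carrying three triangles. *Combinatorics (Keszthely, 1976)*, 1978.
- **[RV13]** L. Roditty, V. Vassilevska Williams. Fast approximation algorithms for the diameter and radius of sparse graphs. STOC 2013.
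- **[Sub26]** *Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.* Preprint, 2026.
- **[VW18]** V. Vassilevska Williams, R. Williams. Subcubic equivalences between path, matrix, and triangle problems. *J. ACM*, 2018.
- **[ZP26]** D. W. Zheng, D. Prigan. Faster planar diameter using pseudoline envelopes. arXiv:2611.05019.
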